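# Finite clusters in slightly supercritical percolation above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the volume and radius tails of finite clusters in high-dimensional percolation at $p=p_c+\varepsilon$, up to constants in the prefactor and the exponent, uniformly as $\varepsilon\downarrow0$. We also bound the truncated two-point function. This gives the supercritical exponents $\gamma'=1$, $\Delta'=2$ and $\nu'=1/2$, and locates the crossover from volume-order to surface-order decay. The main step tests the cluster against independent random interlacements.

## 1. Introduction

Consider bond percolation on $\mathbb Z^d$, $d>6$, with edges $\{x,y\}$ for $0<\|x-y\|_1\le L$. Write $|x|=\|x\|_\infty$ and $\langle x\rangle=\max(1,|x|)$. Let $\mathcal C$ be the cluster of the origin, and put
$$\operatorname{rad}=\sup_{x\in\mathcal C}|x|,\qquad \tau_p(x)=\mathbb P_p(x\in\mathcal C),\qquad \tau^f_p(x)=\mathbb P_p(x\in\mathcal C,\ |\mathcal C|<\infty).$$
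We assume
$$\tau_{p_c}(x)\asymp\langle x\rangle^{2-d}.\tag{MF}$$
This is a theorem for the nearest-neighbour lattice when $d\ge11$, and for every $d>6$ when $L$ is large [12, 14, 15]. Our results are unconditional in those cases.

**Theorem.** Assume $d>6$ and (MF). There are $c,C,\varepsilon_0>0$, depending only on $d$ and $L$, with the following property. Let $p=p_c+\varepsilon$ with $0<\varepsilon\le\varepsilon_0$, and set
$$\Psi=\min\big\{\varepsilon^2n,\ \varepsilon^{5/2}(n/\varepsilon)^{(d-1)/d}\big\}.$$
Then, for all $n,r\ge1$ and $x\in\mathbb Z^d$,
$$c\,n^{-1/2}e^{-C\Psi}\le\mathbb P_p(n\le|\mathcal C|<\infty)\le C\,n^{-1/2}e^{-c\Psi},\tag{A}$$
$$c\,r^{-2}e^{-C\sqrt\varepsilon\,r}\le\mathbb P_p(r\le\operatorname{rad}<\infty)\le C\,r^{-2}e^{-c\sqrt\varepsilon\,r},\tag{B}$$
$$\tau_p^f(x)\le C\langle x\rangle^{2-d}e^{-c\sqrt\varepsilon\,|x|}.\tag{C}$$

The two terms of $\Psi$ cross at $n=\varepsilon^{1-d/2}$. Below this size the tail has the subcritical form. Above it, the cost is that of a droplet of density $\varepsilon$ whose boundary costs $\varepsilon^{5/2}$ per unit area.

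**Corollary.** For each fixed integer $k\ge1$,
$$\mathbb E_p[|\mathcal C|^k;|\mathcal C|<\infty]\asymp\varepsilon^{1-2k}.$$
The supercritical correlation length is of order $\varepsilon^{-1/2}$, whether it is defined by the exponential rate in (B) or as $\big(\sum|x|^2\tau^f_p(x)/\sum\tau_p^f(x)\big)^{1/2}$. Thus $\gamma'=1$, $\Delta'=2$ and $\nu'=1/2$.

*Proof.* Sum (A), using $\min\{\varepsilon^2n,(\varepsilon^2n)^{(d-1)/d}\}\le\Psi\le\varepsilon^2n$. This gives the moments, including $\sum\tau^f_p\asymp1/\varepsilon$. By (C), $\sum|x|^2\tau_p^f(x)\le C\varepsilon^{-2}$. Also by (C), the region $|x|\le c\varepsilon^{-1/2}$ carries at most half of $\sum\tau^f_p$ when $c$ is small. ∎

### Previous results

For fixed $p>p_c$, the radius of a finite cluster has an exponential tail and the volume has a surface-order tail, by Chayes–Chayes–Newman, Kesten–Zhang and Grimmett–Marstrand [7, 13, 19]. Cerf [5] established the Wulff construction. These results do not determine the dependence on $\varepsilon$. Duminil-Copin, Kozma and Tassion [8] bounded the correlation length by $\exp(C\varepsilon^{-2})$ in every dimension.

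In high dimensions, the subcritical versions of (B) and (C) are due to Hutchcroft, Michta and Slade [18]. The subcritical version of (B) was proved independently in [6]. Hutchcroft [16] obtained sharp slightly supercritical estimates on nonamenable graphs satisfying the $L^2$ boundedness condition, and discussed the Euclidean problem.

Two recent papers come closest.

- Gu, Hutchcroft and Li [11] determine the near-critical diffusivity, time constant and slab threshold, for $d\ge9$ under a two-point hypothesis. They state that the sharp theory of large finite clusters remains open.
- Bai, Gu and Peres [2] determine the two-point functions of invasion percolation and the minimal spanning forest. They use capacity and sprinkled boundary edges to control the volume moments and radius tail of a stopped invasion. Those auxiliary estimates are the closest precedent for our upper bounds on moments, and for our use of capacity with sprinkling.

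What is new here is (A)–(C) at all scales, including the exponential rates and the crossover.

### The idea

Procaccia and Zhang [23] show that a critical branching random walk conditioned to survive has stochastic dimension four, by decomposing at common ancestors and convolving Green functions. They then decide when independent Poisson clouds of such objects meet by adding dimensions, following [4, 22].

A similar dimension count applies to a near-critical cluster, of dimension four, and a Poisson cloud of random walks, each of dimension two. Since $4+2<d$, their intersections do not clump, so the capacity of the cluster is comparable to its volume (Lemma 1).

We then use the cloud in place of the usual ghost field. Making the cloud avoid a finite cluster has an exponential cost proportional to the cluster's capacity. Preventing every sprinkled boundary edge from leading to the cloud has a larger cost, also proportional to capacity. The difference makes the finite cluster unlikely (Proposition 4).

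## 2. Tools

Couple all parameters by independent uniform edge labels, an edge being $p$-open if its label is at most $p$. Let $D$ be the degree and $B_r=[-r,r]^d\cap\mathbb Z^d$. For a function $w$, write $w(A)=\sum_{x\in A}w(x)$. Throughout, $\varepsilon$ is sufficiently small.

We use the Harris inequality, Russo's formula, and the van den Berg–Kesten–Reimer (BKR) inequality for events with disjoint finite witnesses [10, 24]. We also use the tree-graph inequality [1]. It bounds the probability that $j+1$ points are connected by a sum of $(2j-3)!!$ tree diagrams, each with $2j-1$ two-point functions.

**Known estimates.** Under (MF), Theorems 1.1 and 1.2 of [18] give
$$\tau_{p_c-\delta}(x)\le C\langle x\rangle^{2-d}e^{-c\sqrt\delta|x|},\tag{1}$$
$$cr^{-2}e^{-C\sqrt\delta r}\le\mathbb P_{p_c-\delta}(\operatorname{rad}\ge r)\le Cr^{-2}e^{-c\sqrt\delta r}.\tag{2}$$
The upper bounds hold for $0\le\delta<p_c$, and the lower bound for $0\le\delta\le p_c/2$.

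Condition (MF) implies the triangle condition. Hence [3, 9]
$$\mathbb P_{p_c}(|\mathcal C|\ge n)\asymp n^{-1/2},\tag{3}$$
and the critical cluster has intrinsic radius at least $\ell$ with probability at most $C/\ell$ [20].

**Thinning.** Given the $p$-open edges, a chosen $p$-open path of length at most $\ell$ is $p'$-open with probability at least $(p'/p)^\ell$, for $p'<p$. A geodesic that survives remains a geodesic.

So, at $p=p_c+\varepsilon$ and for $1\le\ell\le1/\varepsilon$, the intrinsic radius is at least $\ell$ with probability at most $C/\ell$. Thinning to $p_c(1-1/(2\ell))$ and summing (1) shows that the intrinsic ball of radius $\ell$ has mean size at most $C\ell$. Take $\ell=\lfloor\min(\sqrt n,1/\varepsilon)\rfloor$ and use Markov's inequality, or take $\ell=\lfloor\min(r^2,1/\varepsilon)\rfloor$ and use thinning with (2). This gives
$$\mathbb P_p(|\mathcal C|\ge n)\le C(n^{-1/2}+\varepsilon),\qquad \mathbb P_p(\operatorname{rad}\ge r)\le C(r^{-2}+\varepsilon).\tag{4}$$

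**Changing the parameter.** The following comparison is in the spirit of [21]. Let $\mathbb P^-,\mathbb P^0,\mathbb P^+$ be product measures with parameters $p_0-\delta,p_0,p_0+\delta$, all near $p_c$, on some set of edges. Suppose they agree elsewhere. Let $E$ be a collection of finite clusters of the origin, each touching at most $m$ edges of that set. Then
$$\mathbb P^0(E)^2\le e^{C\delta^2m}\,\mathbb P^-(E)\,\mathbb P^+(E).\tag{5}$$
Indeed, the probability of a given cluster, viewed as a subgraph, is a product over the edges touching it. We have $z^2\le e^{C\delta^2}(z-\delta)(z+\delta)$ for $z\in\{p_0,1-p_0\}$. This proves (5) for a single cluster, and Cauchy–Schwarz gives the general case.

**Capacity.** Let $G(x)\asymp\langle x\rangle^{2-d}$ be the Green function of simple random walk, and write $G\nu=G*\nu$. A finite set $A$ has an equilibrium measure $e_A$, of mass $\operatorname{cap}A\le|A|$, with $Ge_A\le1$ everywhere. Capacity is monotone and subadditive. Moreover
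$$\operatorname{cap}A=\max_{\nu\text{ supported on }A}\{2\nu(A)-\langle\nu,G\nu\rangle\},\tag{6}$$
with the maximum attained at $e_A$. We use the standard bounds
$$G1_H\le C|H|^{2/d},\qquad G*G(x)\le C\langle x\rangle^{4-d},\qquad G*G*G(0)<\infty.$$
For each $h>0$, Sznitman's random interlacement [25] is a random set $\mathcal I^h$ such that
$$\mathbb P(\mathcal I^h\cap A=\emptyset)=e^{-h\operatorname{cap}A}\quad\text{for all finite }A.\tag{7}$$

**Cutsets.** Call a set *$*$-connected* if it is connected by steps of sup-norm one. In the nearest-neighbour lattice, or in a cube of it, the endpoints of a finite minimal edge cutset between two vertices form a $*$-connected set. This follows from [26, Lemma 1], since unit squares generate the cycle space.

## 3. Finite clusters have small capacity

Let $\lambda\ge1$ be large and $\eta>0$ small. We fix $\lambda$ in Corollary 5 and $\eta$ in Proposition 8. Constants do not depend on either parameter until it has been fixed. Put
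$$R=\lceil\sqrt{\lambda/\varepsilon}\rceil,\qquad N=R^{d-2},\qquad q=p_c-c_1R^{-2},\qquad s=\frac{p-q}{1-q}.$$
Note that $N\ge R^5$ and $\varepsilon\le s\le C\varepsilon$.

By Russo's formula and BKR, $\tau_{p_c}(x)-\tau_q(x)\le Cc_1R^{-2}\langle x\rangle^{4-d}$. Fix $c_1$ small. Together with (1), this gives a constant $a>0$ such that
$$\tau_q(x)\ge cG(x)\ \text{ for }|x|\le2R,\qquad \tau_q(x)\le CG(x)e^{-2a|x|/R}\ \text{ for all }x.\tag{8}$$

Call $w:\mathbb Z^d\to[0,1]$ *slowly varying* if $w(y)\le e^{a|x-y|/R}w(x)$ for all $x,y$. Let $K$ be the $q$-cluster of a vertex $u$. Since $\sum_x\tau_q(x)e^{a|x|/R}\le CR^2$, the tree-graph inequality gives, for such $w$,
$$\mathbb E\big[w(K)|K|^{j-1}\big]\le j!\,(CR^4)^jR^{-2}w(u),\qquad j\ge1.\tag{9}$$

Partition $\mathbb Z^d$ into *boxes* $Q_z=Rz+\{0,\dots,R-1\}^d$. Two boxes are *adjacent* if their indices are nearest neighbours. Given a finite set $A$, call $Q$ *$A$-sparse* if $\operatorname{cap}(A\cap Q)\le\eta N$, and *$A$-dense* otherwise.

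Let $Y\ge1$, and let $K$ be another finite set. A vertex $y\in K$ is *wasted* if its box $Q$ is $A$-sparse and
$$Ge_{A\cap Q}(y)>1/2\quad\text{or}\quad G1_K(y)>Y.$$
The set $X(A,K)$ of wasted vertices is increasing in $K$.

**Lemma 1.** (a) For every $A$-sparse box $Q$,
$$\operatorname{cap}((A\cup K)\cap Q)-\operatorname{cap}(A\cap Q)\ge\frac{|(K\cap Q)\setminus X(A,K)|}{4Y}.$$
(b) If $A$ is deterministic, $K$ is the $q$-cluster of $u$, and $w$ is slowly varying, then
$$\mathbb E\,w(X(A,K))\le C(\eta^{2/d}+Y^{-1})R^2w(u).$$

*Proof.* (a) Put $K'=(K\cap Q)\setminus X(A,K)$ and use $\nu=e_{A\cap Q}+t1_{K'}$ in (6). The increment is at least $2t|K'|-t|K'|-t^2Y|K'|$. Take $t=1/(2Y)$.

(b) For a sparse box $Q$, let $H_Q=\{y\in Q:Ge_{A\cap Q}(y)>1/2\}$. Then
$$|H_Q|\le2\sum_{y\in Q}Ge_{A\cap Q}(y)\le CR^2\operatorname{cap}(A\cap Q)\le C\eta R^d.$$
By (8), the first kind of waste contributes at most
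$$Cw(u)\sum_{Q\text{ sparse}}e^{-a\operatorname{dist}(u,Q)/R}|H_Q|^{2/d}\le C\eta^{2/d}R^2w(u).$$
For the second kind, use Markov's inequality and decompose at the branch point $z$ of $u,y,y'$. The contribution is at most
$$\frac1Y\sum_{z,y,y'}\tau_q(z-u)\tau_q(y-z)\tau_q(y'-z)G(y-y')w(y)\le\frac CY\,G^{*3}(0)\sum_z\tau_q(z-u)w(z).$$
This is at most $CR^2w(u)/Y$. ∎

For $0\in\Lambda\subseteq\mathbb Z^d$, let $\mathcal C_\Lambda$ be the $p$-cluster of $0$ in the graph induced on $\Lambda$. The next lemma supplies the polynomial prefactors.

**Lemma 2.** Suppose a random variable $F$ satisfies $\mathbb EF\le1+C\varepsilon$ and $F\ge\exp(-|\mathcal C_\Lambda|/R^4)$, where $e^{-\infty}=0$. Then $\mathbb P(F\ge e^x)\le C'\varepsilon/(e^x-1)$ for all $x>0$.

*Proof.* By (4),
$$\mathbb E(F-1)_+=\mathbb EF-1+\mathbb E(1-F)_+\le C\varepsilon+\mathbb E\min(1,|\mathcal C|/R^4)\le C'\varepsilon.$$
Apply Markov's inequality. ∎

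**The exploration.** For $A\subseteq\Lambda$, let $\partial A$ be the set of edges $e=(e^-,e^+)$ from $A$ to $\Lambda\setminus A$. Start with $A_0$, the $q$-cluster of $0$ in $\Lambda$. At step $i\ge1$, choose an untested edge $e_i\in\partial A_{i-1}$ by a fixed rule, and test whether it is $p$-open. If it is, reveal the $q$-cluster $K_i$ of $e_i^+$ in $\Lambda\setminus A_{i-1}$. Otherwise put $K_i=\emptyset$. Set $A_i=A_{i-1}\cup K_i$. Stop when no untested boundary edge remains.

Before step $i$, the edge $e_i$ is known only to be $q$-closed, and no edge inside $\Lambda\setminus A_{i-1}$ has been examined. So the test succeeds with conditional probability $s$, and $K_i$ is then a fresh cluster. The exploration stops exactly when $\mathcal C_\Lambda$ is finite. In that case its final set is $\mathcal C_\Lambda$, and every edge of $\partial\mathcal C_\Lambda$ has been tested.

For a target set $T$, define
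$$\operatorname{Esc}(A,T)=\sum_{e\in\partial A}\mathbb P_q(e^+\leftrightarrow T\text{ in }\Lambda\setminus A).$$

**Lemma 3.** For every deterministic $T$,
$$\mathbb E\big[e^{s\operatorname{Esc}(\mathcal C_\Lambda,T)};\ |\mathcal C_\Lambda|<\infty,\ \mathcal C_\Lambda\cap T=\emptyset\big]\le1.$$

*Proof.* Given the past, $K_i$ meets $T$ with probability
$$\pi_i=s\,\mathbb P_q(e_i^+\leftrightarrow T\text{ in }\Lambda\setminus A_{i-1}).$$
Since $e^\pi(1-\pi)\le1$, the process $e^{\pi_1+\dots+\pi_i}1\{A_i\cap T=\emptyset\}$ is a nonnegative supermartingale. If the exploration stops, then $\sum_i\pi_i\ge s\operatorname{Esc}(\mathcal C_\Lambda,T)$, because every final boundary edge was tested and $A_{i-1}\subseteq\mathcal C_\Lambda$. Apply Fatou's lemma. ∎

For a set $S$ of boxes, let $S^+$ consist of $S$ and all boxes adjacent to it. Put
$$\Phi_S(A)=\sum_{Q\in S^+}\operatorname{cap}(A\cap Q).$$

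**Proposition 4.** There are constants $M,\lambda_0,\eta_0$ such that the following holds for $\lambda\ge\lambda_0$ and $\eta\le\eta_0$. Let $S$ be a deterministic set of boxes, and let $\Lambda\ni0$ contain every vertex within distance $MR$ of $S^+$. Then, for $t>0$,
$$\mathbb P\big(|\mathcal C_\Lambda|<\infty,\ \text{all boxes of }S\text{ are }\mathcal C_\Lambda\text{-sparse},\ \Phi_S(\mathcal C_\Lambda)\ge t\big)\le\frac{C\varepsilon}{e^{c\lambda t/R^4}-1}.$$

*Proof.* Let $h=c_2R^{-4}$, where $c_2\le1$ is a small constant. Take interlacements $\mathcal I_Q^h$, $Q\in S$, independent of each other and of the percolation. Put $T=\bigcup_{Q\in S}(\mathcal I_Q^h\cap Q)$. By (7),
$$\mathbb P(T\cap A=\emptyset)=\exp\Big(-h\sum_{Q\in S}\operatorname{cap}(A\cap Q)\Big).\tag{10}$$
For finite $A$ define
$$F(A)=\mathbb E_T\big[e^{s\operatorname{Esc}(A,T)};\ T\cap A=\emptyset\big],$$
and put $F(A)=0$ for infinite $A$. Lemma 3 gives $\mathbb EF(\mathcal C_\Lambda)\le1$, and (10) gives $F(A)\ge e^{-h|A|}$. By Lemma 2, it suffices to prove
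$$\log F(A)\ge c\lambda h\,\Phi_S(A)\tag{11}$$
for every finite $A\subseteq\Lambda$ such that all boxes of $S$ are $A$-sparse.

*Step 1: last exit from $A$.* Suppose $T\cap A=\emptyset$ and $u\in A$. Split a simple path from $u$ to $T$ at its last exit from $A$. By BKR,
$$\mathbb P_q(u\leftrightarrow T\text{ in }\Lambda)\le\sum_{e\in\partial A}\tau_q(e^--u)\,\mathbb P_q(e^+\leftrightarrow T\text{ in }\Lambda\setminus A).$$
The measure $\mu=\sum_{Q\in S^+}e_{A\cap Q}$ has mass $\Phi_S(A)$. By (8),
$$\tau_q*\mu(x)\le C\sum_Qe^{-2a\operatorname{dist}(x,Q)/R}\le C.$$
Integrating the last-exit bound against $\mu$ therefore gives
$$\operatorname{Esc}(A,T)\ge c\sum_u\mu(u)\,\mathbb P_q(u\leftrightarrow T\text{ in }\Lambda).\tag{12}$$

*Step 2: hitting the conditioned cloud.* Fix $u$ in a box of $S^+$, and choose $Q\in S$ equal or adjacent to that box. Let $K$ be an independent $q$-cluster of $u$ in the whole lattice. Put
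$$\Delta=\big[\operatorname{cap}((A\cup K)\cap Q)-\operatorname{cap}(A\cap Q)\big]\,1\{K\subseteq u+B_{MR}\}.$$
Then $0\le\Delta\le|K|$, so $\mathbb E\Delta^2\le CR^6$ by (9). We also have
$$\mathbb E|K\cap Q|\ge cR^2,\qquad \mathbb E\big[|K|;K\not\subseteq u+B_{MR}\big]\le CR^2/M.$$
The first bound follows from (8), and the second from Cauchy–Schwarz, (9) and (2). Apply Lemma 1 with $w=1$. Choosing $Y$ and $M$ large and $\eta_0$ small yields
$$\mathbb E\Delta\ge cR^2.\tag{13}$$
By (10), if $c_2$ is small enough,
$$\mathbb E_T\big[\mathbb P_q(u\leftrightarrow T\text{ in }\Lambda)\bigm|T\cap A=\emptyset\big]\ge\mathbb E[1-e^{-h\Delta}]\ge h\mathbb E\Delta-\tfrac12h^2\mathbb E\Delta^2\ge chR^2.$$

*Step 3: comparing the costs.* Apply Jensen's inequality conditionally on $T\cap A=\emptyset$. With (10) and (12), this gives
$$\log F(A)\ge-h\Phi_S(A)+c\,sR^2h\,\Phi_S(A).$$
Since $sR^2\ge\lambda$, we obtain (11) for large $\lambda_0$. ∎

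**Corollary 5.** If $\lambda$ is a sufficiently large constant, then for all $\eta\le\eta_0$ and all finite $\Lambda\supseteq B_{(M+2)R}$,
$$\mathbb P(Q_0\text{ is }\mathcal C_\Lambda\text{-dense})\ge cR^{-2}.$$

*Proof.* Use (13) with $A=\emptyset$, $u=0$ and $Q=Q_0$. In the monotone coupling, $\Delta\le\operatorname{cap}(\mathcal C_\Lambda\cap Q_0)$. By (3), $\mathbb E\min(\Delta,\alpha R^4)\le C\sqrt\alpha R^2$. So $\mathbb E[\Delta;\Delta>\alpha R^4]\ge cR^2$ for a small constant $\alpha$. Cauchy–Schwarz then gives $\mathbb P(\Delta>\alpha R^4)\ge cR^{-2}$.

By Proposition 4 with $S=\{Q_0\}$, the probability that this happens and $Q_0$ is sparse is at most $C\lambda R^{-2}/(e^{c\alpha\lambda}-1)$. For large $\lambda$ this is at most half the preceding lower bound. ∎

Fix such a $\lambda$. From now on $R\asymp\varepsilon^{-1/2}$ and $sR^2\le C$.

## 4. From capacity to volume

The next lemma uses a tree-splitting argument of the kind found in [17].

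**Lemma 6.** If $w:\mathbb Z^d\to[0,1]$ and $t\ge C(R^{-2}\|w\|_1+R^4)$, then
$$\mathbb P_p(|\mathcal C|<\infty,\ w(\mathcal C)\ge t)\le e^{-ct/R^4}.$$

*Proof.* Put $m=R^4$ and $k=\lfloor t/((D+1)m)\rfloor$. On the event in question, root a spanning tree of $\mathcal C$. Repeatedly remove a minimal descendant subtree of $w$-mass at least $m$. Each piece has mass at most $Dm+1$. So we obtain $k$ disjoint open trees, each of mass at least $m$ and hence with at least $m$ vertices.

Sum $\prod_iw(y_i)$ over all tuples $(y_1,\dots,y_k)$ for which the events "the cluster of $y_i$ has at least $m$ vertices" occur disjointly. On our event this sum is at least $k!\,m^k$. By BKR and (4), its mean is at most $(CR^{-2}\|w\|_1)^k$. The probability is therefore at most $(eCR^{-2}\|w\|_1/(km))^k\le e^{-k}$. ∎

Suppose $\mathcal C$ is finite. Only finitely many boxes are $\mathcal C$-dense. Define the *exterior* $S(\mathcal C)$ to be the infinite component of the $\mathcal C$-sparse boxes. We identify a set of boxes with its union.

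A *boundary pair* of $S=S(\mathcal C)$ is an adjacent pair $Q\in S$, $Q'\notin S$. The box $Q'$ is necessarily dense. Let $b$ be the number of boundary pairs, and set
$$Z=|\mathcal C\cap S|+bN.$$
Thus $Z$ counts volume in the exterior and surface area around the dense regions. If $b=0$, then $S=\mathbb Z^d$ and $Z=|\mathcal C|$.

**Lemma 7.** The number of exteriors with $b\ge1$ that can occur with $Z<t$ is at most $\exp(C(t/N)\log R)$. It is zero if $t\le N$.

*Proof.* The second claim is immediate, so assume $t>N$. Let $\mathcal W$ consist of the boxes in boundary pairs and the boxes of $S$ that meet $\mathcal C$. Then $|\mathcal W|\le t$.

We claim that $\mathcal W$ is $*$-connected. Each component $H$ of $S^c$ has connected complement. So its boundary pairs form a minimal cutset, and their boxes form a $*$-connected set. Each $H$ contains a dense box and therefore meets $\mathcal C$. The boxes meeting $\mathcal C$ are $*$-connected, since $R\ge L$. Whenever a $*$-step enters or leaves $H$, a block of $2^d$ boxes containing that step also contains a boundary pair of $H$. Passages through $H$ can thus be rerouted along its boundary, which proves the claim.

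Either $Q_0\in\mathcal W$, or $Q_0$ is surrounded by the boundary of some $H$. So $\mathcal W$ comes within index distance $2b$ of $Q_0$. A depth-first tour of $\mathcal W$ now lists all boundary pairs, with successive index displacements, starting from $0$, of total $\ell^1$-length at most $Ct$.

Pad the list by repetition to length $b_*=\lfloor t/N\rfloor$. There are at most $(Ct/b_*)^{db_*}\le(CN)^{db_*}$ such lists, and the list determines $S$. ∎

**Proposition 8.** For a suitable constant $\eta$ and all $t\ge R^4$,
$$\mathbb P_p(|\mathcal C|<\infty,\ Z\ge t)\le CR^{-2}e^{-ct/R^4}.$$

*Proof.* It suffices to prove a bound of this form for each event
$$E_S=\{|\mathcal C|<\infty,\ S(\mathcal C)=S,\ t\le Z<2t\}.$$
Indeed, $N\ge R^5$, so the factor from Lemma 7 is absorbed in the exponent. We can then sum over dyadic multiples of $t$.

Fix $S$ with $bN<2t$, and let $w(y)=e^{-a\operatorname{dist}(y,S)/R}$. This function is slowly varying and equals one on $S$.

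*Step 1: weighted volume.* For $y\notin S$, a nearest point of $S$ lies within distance $2R$ of a boundary pair. Hence
$$R^{-2}\|w1_{S^c}\|_1\le CbN\le Ct.$$
Apply Lemma 6 to $w1_{S^c}$. Outside an event of probability $e^{-ct/R^4}$, on $E_S$ we have
$$w(\mathcal C)\le C_3t,\tag{14}$$
where $C_3\ge2$ does not depend on $\eta$. If $b=0$, no exceptional event is needed. If $b\ge1$, then $t\ge R^5/2$, so the exceptional probability is at most $CR^{-2}e^{-c't/R^4}$.

*Step 2: total waste.* Run the exploration with $\Lambda=\mathbb Z^d$. Put $X_0=|A_0|$ and $X_i=w(X(A_{i-1},K_i))$ for $i\ge1$, with a value of $Y$ to be chosen afresh. Let $h'=\kappa R^{-4}$, with $\kappa$ small.

Given the past and a successful test, $K_i$ is stochastically contained in a full-lattice $q$-cluster of $e_i^+$. Expand the exponential, using Lemma 1(b) for the linear term and (9) for the others. This gives
$$\mathbb E[e^{h'X_i}-1\mid\text{past}]\le C\,sR^2(\eta^{2/d}+Y^{-1}+\kappa)\,h'w(e_i^+).$$
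Also $\mathbb Ee^{h'X_0}\le1+CR^{-2}$ by (9). Each edge is tested at most once, so $\sum_iw(e_i^+)\le Cw(\mathcal C)$.

Choose $\eta\le\eta_0$ and $\kappa$ small, and $Y$ large, so that the displayed bounds sum to at most $h'w(\mathcal C)/(8C_3)$. The corresponding exponential supermartingale shows that
$$F=\exp\Big(h'\sum_{i\ge0}X_i-\frac{h'w(\mathcal C)}{8C_3}\Big)1\{|\mathcal C|<\infty\}$$
has mean at most $1+CR^{-2}$. Also $F\ge e^{-|\mathcal C|/R^4}$.

If $\mathcal C$ is finite, (14) holds, and $\sum X_i\ge t/4$, then $F\ge e^{h't/8}$. By Lemma 2 this has probability at most $CR^{-2}e^{-ct/R^4}$.

*Step 3: the remaining case.* Suppose that $E_S$ holds and $\sum X_i<t/4$. All boxes of $S$ are sparse throughout the exploration. Summing Lemma 1(a) gives
$$|\mathcal C\cap S|\le t/4+4Y\sum_{Q\in S}\operatorname{cap}(\mathcal C\cap Q).$$
Every box of $S^+\setminus S$ is dense, so
$$bN\le\frac{2d}\eta\sum_{Q\in S^+\setminus S}\operatorname{cap}(\mathcal C\cap Q).$$
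Since $Z\ge t$, it follows that $\Phi_S(\mathcal C)\ge ct$. Proposition 4 bounds the probability of this case. ∎

## 5. Upper bounds

### Volume

For $n\le CR^4$, use (4). For larger $n$, put
$$t=\beta\min\{n,\ N(n/N)^{(d-1)/d}\},$$
where $\beta\le1/2$ is a small constant. Then $t/R^4\asymp\Psi$, and we may assume $t\ge R^4$. By Proposition 8, the event $Z\ge t$ has probability at most $CR^{-2}e^{-c\Psi}$.

Suppose instead that $Z<t$ and $n\le|\mathcal C|<\infty$. Then $|\mathcal C\setminus S|\ge n/2$. In particular $b\ge1$, so $n\ge N$. By the lattice isoperimetric inequality, $S^c$ consists of at most $b^{d/(d-1)}\le\beta n/N$ boxes. Thus $R^{-2}\|1_{S^c}\|_1\le\beta n$.

For small $\beta$, Lemmas 6 and 7 bound the probability of this case by
$$\exp\big(C(n/N)\log R-cn/R^4\big)\le CR^{-2}e^{-c'\Psi}.$$
Finally, $R^{-2}=n^{-1/2}(n/R^4)^{1/2}$ and $\Psi\ge c(n/R^4)^{(d-1)/d}$. So we may replace $R^{-2}$ by $n^{-1/2}$ after decreasing $c$. This proves the upper bound in (A).

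### Radius

For $r\le CR$, use (4). For larger $r$, put $t=\beta rR^3\ge R^4$, with a new small constant $\beta$. Proposition 8 bounds the probability of $Z\ge t$ by $CR^{-2}e^{-c\beta r/R}$.

For a fixed $S$, let
$$E=\{r\le\operatorname{rad}<\infty,\ S(\mathcal C)=S,\ Z<t\}.$$
Let $\mathbb P^-$ and $\mathbb P^+$ have parameters $q$ and $2p-q$ on edges with both endpoints in $S$, and parameter $p$ elsewhere. A cluster in $E$ touches at most $Dt$ such edges. By (5) and (4),
$$\mathbb P_p(E)^2\le CR^{-2}e^{C\beta r/R}\,\mathbb P^-(\operatorname{rad}\ge r).\tag{15}$$
If $b=0$, the last probability is at most $CR^{-2}e^{-cr/R}$ by (2). If $b\ge1$, we claim that
$$\mathbb P^-(\operatorname{rad}\ge r)\le R^{Cb}e^{-ar/R}.\tag{16}$$

Let $H_i$ be the components of $S^c$, with $b_i$ boundary pairs each. Let $\hat H_i$ be the set of vertices within distance $L$ of $H_i$. Every layer of boxes meeting $H_i$ contains one of its boundary pairs. So $\operatorname{diam}\hat H_i\le3Rb_i$, and $\prod_i|\hat H_i|\le R^{Cb}$.

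Follow a simple open path from $0$ to distance $r$. On first meeting an unused $\hat H_i$, jump to the path's last visit to $\hat H_i$ and declare that set used. Break ties by index. This leaves at most $b+1$ edge-disjoint segments. None contains an edge with both endpoints in one $\hat H_i$, so all their edges lie in $S$. Their displacements sum to at least $r-3Rb$.

Apply BKR, and insert the factor $e^{a|y-x|/R}$ for each segment from $x$ to $y$. Summing over the end of a segment costs at most $CR^2$. Summing over the ends of all jumps costs at most $\prod_i|\hat H_i|$. Hence
$$\mathbb P^-(\operatorname{rad}\ge r)\le e^{-a(r-3Rb)/R}R^{Cb}\sum_{j=1}^{b+1}(CR^2)^j,$$
which proves (16).

When $b\ge1$, we have $b\le t/N\le r/R^2$, and in particular $r\ge R^2$. Both $R^{Cb}$ and the number of possible $S$ are at most $\exp(Cr\log R/R^2)$. Choose $\beta$ small and sum the square roots of (15) over $S$. We obtain
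$$\mathbb P_p(r\le\operatorname{rad}<\infty)\le CR^{-2}e^{-cr/R}\le Cr^{-2}e^{-c'r/R}.$$
This is the upper bound in (B).

### The truncated two-point function

Put $\ell=R^2$. Let $k(x)$ be the probability of a $p$-open path from $0$ to $x$ of length at most $2\ell$. Thinning gives $k\le C\tau_q$. Let $\sigma(x)$ be the probability of a simple $p$-open path from $0$ to $x$ with length in $[\ell,2\ell]$.

Such a path can be cut into $d+1$ pieces in at least $c\ell^d$ ways. So BKR gives $\sigma\le C\ell^{-d}k^{*(d+1)}$. By Young's inequality and (8),
$$e^{a|x|/R}k^{*(d+1)}(x)\le\big\|ke^{a|\cdot|/R}\big\|_{(d+1)/d}^{d+1}\le CR^{d+2}.$$
Therefore $\sigma(x)\le CR^{2-d}e^{-a|x|/R}$.

Suppose $\mathcal C$ is finite and contains a simple path from $0$ to $x$ longer than $2\ell$. Let $y$ be any vertex of the path between $\ell$ and $2\ell$ steps from its end. The initial segment and the closed edge boundary of $\mathcal C$ witness the event $\{y\in\mathcal C,\ |\mathcal C|<\infty\}$. This witness is disjoint from the final segment. There are at least $\ell$ choices of $y$, so BKR yields
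$$\tau^f_p(x)\le k(x)+\ell^{-1}\sum_y\tau_p^f(y)\,\sigma(x-y).\tag{17}$$

The upper bound in (A) gives $\mathbb E_p[|\mathcal C|^j;|\mathcal C|<\infty]\le CR^{4j-2}$ for $j=1,2$. For small $a'\in(0,a]$, the upper bound in (B) gives
$$\mathbb E_p[e^{2a'\operatorname{rad}/R};\ R<\operatorname{rad}<\infty]\le CR^{-2}.$$
Split according to whether $\operatorname{rad}\le R$, and use Cauchy–Schwarz:
$$\sum_y\tau_p^f(y)e^{a'|y|/R}\le CR^2+C(R^6)^{1/2}(R^{-2})^{1/2}\le CR^2.$$
Now (17) gives $\tau^f_p(x)\le C\tau_q(x)+CR^{2-d}e^{-a'|x|/R}$, which implies (C).

## 6. Lower bounds

### Radius, and volume below the crossover

By (3), for a large constant $C'$ the event $E=\{n\le|\mathcal C|\le C'n\}$ has critical probability at least $cn^{-1/2}$. Its probability at $p_c-\varepsilon$ is at most $Cn^{-1/2}$. Apply (5) with $p_0=p_c$ and $\delta=\varepsilon$:
$$\mathbb P_p(E)\ge cn^{-1/2}e^{-C\varepsilon^2n}.$$
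This proves the lower bound in (A) for $n\le N$, where $\Psi\asymp\varepsilon^2n$.

For the radius, let $E=\{\operatorname{rad}\ge r,\ |\mathcal C|\le m\}$, where $m=C'r\min(r,R)^3$. By (3) and (9),
$$\mathbb P_q(|\mathcal C|>m)\le\min\Big\{Cm^{-1/2},\ \frac{CR^{-2}}{e^{cm/R^4}-1}\Big\}.$$
Use the first bound when $r\le R$ and the second when $r>R$. For large $C'$, (2) then gives $\mathbb P_q(E)\ge cr^{-2}e^{-Cr/R}$. We also have $\mathbb P_{2q-p}(E)\le Cr^{-2}$ and $\varepsilon^2m\le Cr/R$. Applying (5) with $p_0=q$ and $\delta=p-q$ proves the lower bound in (B).

### Volume above the crossover

We build a large cluster in a cube and then cut the cube off from infinity. The first lemma bounds the cost of the cut.

**Lemma 9.** Let $W=\lfloor c_4R\rfloor$, with $c_4$ a small constant. Let $E$ be the event that an open path joins $B_W$ to $B_{7W}^c$. Then $\mathbb P_p(E^c)\ge\exp(-CR^{d-6})$.

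*Proof.* The event $E$ depends only on edges in $B_{8W}$. Put
$$\chi_W=\max_v\sum_y\mathbb P_p(v\leftrightarrow y\text{ in }B_{8W}).$$
Splitting a path at its first edge that is not $p_c$-open gives $\chi_W\le CW^2+C\varepsilon W^2\chi_W$. So $\chi_W\le CW^2$ when $c_4$ is small.

Call the set of edges with both endpoints in $B_{6W}\setminus B_{2W}$ the *band*. For $-\varepsilon\le\delta\le p_c$, let $\mathbf P_\delta$ have parameter $p_c-\delta$ on the band and $p$ elsewhere. Then $\mathbf P_{p_c}(E^c)=1$ and $\mathbf P_{-\varepsilon}=\mathbb P_p$.

For $e$ in the band, let $J_e$ be the event that some simple path in $B_{8W}$ from $B_W$ to $B_{7W}^c$ uses $e$ and has all its other edges open. This event is increasing. If $e$ is closed and pivotal for $E$, then $J_e\cap E^c$ occurs. Russo's formula and the Harris inequality give
$$-\log\mathbb P_p(E^c)\le\frac1{1-p}\int_{-\varepsilon}^{p_c}\sum_{e\in\text{band}}\mathbf P_\delta(J_e)\,d\delta.\tag{18}$$

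On $J_e$, the endpoints of $e$ have disjoint open arms, each of radius at least $W$. One arm contains a subpath in the band of diameter at least $W$. Let $g(\delta)$ be the maximum, over starting vertices, of the probability of an open simple path in $B_{8W}$ containing such a subpath. By BKR and (4),
$$\mathbf P_\delta(J_e)\le CW^{-2}g(\delta),\qquad g(\delta)\le CW^{-2}.$$

For $\delta>0$, extend the subpath backwards until reaching either the starting vertex or an edge with label in $(p_c-\delta,p]$. The extended subpath is $(p_c-\delta)$-open and has radius at least $W/2$. By BKR and (2),
$$g(\delta)\le C\big(1+(\delta+\varepsilon)\chi_W\big)W^{-2}e^{-c\sqrt\delta W}\le C(1+\delta W^2)W^{-2}e^{-c\sqrt\delta W}.$$
Thus $\int_{-\varepsilon}^{p_c}g\le CW^{-4}$, and the right side of (18) is at most $CW^{d-6}$. ∎

**Lemma 10.** For an integer $k\ge1$, let $\Lambda=B_\rho$ with $\rho=\lceil(k+M+2)R\rceil$. Then
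$$\mathbb P_p(|\mathcal C_\Lambda|\ge\eta Nk^d)\ge cR^{-2}.$$

*Proof.* Let $\mathfrak B=\{Q_z:|z|\le k\}$. Dense and sparse refer to $\mathcal C_\Lambda$. We first show that, for each $Q\in\mathfrak B$,
$$\mathbb P(Q_0\text{ dense},\ Q\text{ sparse})\le e^{-cR^{d-6}}.\tag{19}$$

On this event, the adjacent dense–sparse pairs separate $Q_0$ from $Q$ in $\mathfrak B$. Take a minimal separating subset, with $j$ pairs. Its boxes are $*$-connected, so their indices lie in a cube of side $2j$.

If $2j<2k+1$, deleting this cube leaves $\mathfrak B$ connected, so the cube contains $Q_0$ or $Q$. Otherwise, all of $\mathfrak B$ lies within index distance $2j$ of $Q_0$. In either case there are at most $C^j$ possible cutsets, including the choice of the sparse box in each pair.

For each possibility, let $S$ be its set of sparse boxes. Then $\Phi_S(\mathcal C_\Lambda)\ge j\eta N/(2d)$. Proposition 4 bounds the probability by $Ce^{-cjR^{d-6}}$. Summing over cutsets and over $j$ proves (19).

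By Markov's inequality, the probability that $Q_0$ is dense while at least half of $\mathfrak B$ is sparse is at most $2e^{-cR^{d-6}}$. By Corollary 5, at least half of $\mathfrak B$ is therefore dense with probability at least $cR^{-2}$. Each dense box contains at least $\eta N$ vertices of $\mathcal C_\Lambda$. ∎

Now let $n\ge N$, and take $k=\lceil(n/(\eta N))^{1/d}\rceil$ in Lemma 10. Cover the shell $\{\rho+9W\le|x|<\rho+9W+L\}$ by at most $Ck^{d-1}$ cubes $z+B_W$ with $|z|=\rho+9W$.

By Lemma 9 and the Harris inequality, with probability at least $\exp(-CR^{d-6}k^{d-1})$ none of these cubes is connected to the complement of its cube $z+B_{7W}$. This event forces $\mathcal C$ to be finite. It depends only on edges outside $\Lambda$, so it is independent of $\mathcal C_\Lambda$. Hence
$$\mathbb P_p(n\le|\mathcal C|<\infty)\ge cR^{-2}\exp\big(-CR^{d-6}(n/N)^{(d-1)/d}\big)\ge cn^{-1/2}e^{-C\Psi}.$$
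This completes the proof of the Theorem. ∎
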